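\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}\newcommand{\cC}{\mathcal C}
\newcommand{\id}{\mathrm{id}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Open sets of torus diffeomorphisms without periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, for $r$ large or infinite, the set of $C^r$ diffeomorphisms of the two-torus with no periodic point has non empty interior. In this regularity the closing lemma, the general density theorem and the weak Palis conjecture fail on every closed surface.
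\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Poincar\'e expected recurrent motions to be approximated by periodic ones. The modern form of this expectation is the \emph{closing problem}: if $x$ is a non wandering point of a diffeomorphism $f$ of a closed manifold, is $x$ periodic for some diffeomorphisms arbitrarily $C^r$-close to $f$? Pugh \cite{Pu} proved that it is when $r=1$. He deduced the general density theorem: generically, the periodic points are dense in the non wandering set. The case $r\geq2$ is the tenth problem on Smale's list \cite{Sm2}.

For area preserving diffeomorphisms of closed oriented surfaces, the picture is now known in every regularity. Periodic points are generically dense \cite{AI,CPZ,EH}. Le Calvez and Sambarino \cite{LS} proved that generically there are hyperbolic periodic points, each with a transverse homoclinic orbit. The area provides a quantity, such as the mean rotation vector, which a small smooth perturbation is sure to move.

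Without an invariant area, the expected counterpart of \cite{LS} is the \emph{weak Palis conjecture} \cite{Pa}: every diffeomorphism is a $C^r$ limit of diffeomorphisms which are Morse--Smale or have a transverse homoclinic orbit. For $r=1$ it was proved by Pujals and Sambarino \cite{PS} on surfaces and by Crovisier \cite{Cr} in general. We show that in high regularity it may be impossible to create even one periodic orbit.

\begin{maintheorem}\label{t.torus}
There is an integer $r_*$ such that, for $r_*\leq r\leq\infty$, some non empty open subset of $\Diff^r(\T^2)$ consists of diffeomorphisms without periodic points.
\end{maintheorem}

Earlier obstructions to closing concern other settings. Gutierrez \cite{Gu} gave a counterexample to the $C^2$ closing lemma for a flow on a punctured torus. Herman \cite{He} gave one among Hamiltonian flows, where the symplectic form prescribes a Diophantine rotation vector. Aperiodic surface dynamics of Denjoy type were built by Harrison \cite{Ha} in class $C^2$, by an infinite sequence of adjustments, with no persistence under perturbation.

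The proof has two parts. The first concerns long compositions of finitely many plane diffeomorphisms, each carrying a small unknown error. We show that the composition can be arranged so that, on a tiny disk, it produces any prescribed map while the errors cancel to first order. In the second part we build an annulus map whose return map is such a composition, and for which the prescribed map is the annulus map itself. Renormalization then damps every smooth perturbation. So all nearby maps are infinitely renormalizable, and this leaves no room for a periodic orbit.

\subsection{Precise statements}

Write $\T=\R/\Z$ and $\A=\T\times[-1,1]$. Everything follows from a local result.

\begin{theorem}\label{t.annulus}
There are an integer $r_*$ and a $C^\infty$ embedding $F:\A\to\Int\A$, isotopic to the inclusion, such that no map $C^{r_*}$-close to $F$ has a periodic point.
\end{theorem}

\begin{corollary}\label{c.closing}
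Let $r_*\leq r\leq\infty$.
\begin{enumerate}
\item The $C^r$ closing lemma and the $C^r$ general density theorem are false on every closed manifold of dimension at least two.
\item Every closed surface has a non empty open set of $C^r$ diffeomorphisms which are not Morse--Smale and have finitely many periodic points, hence no transverse homoclinic orbit.
\end{enumerate}
\end{corollary}

The integer $r_*$ is very large and we do not estimate it. The proof says nothing about $2\leq r<r_*$.

Several ideas are borrowed. Renormalizing on a fundamental domain is a method of Yoccoz \cite{Yo}. Arbitrary maps were realized as return maps by Turaev \cite{Tu} and by Berger, Gourmelon and Helfter \cite{BGH}; our use of Lie brackets is close to the latter. Cancelling unknown errors with the faulty maps themselves, and iterating the procedure, comes from quantum control \cite{KV,KLV}. A machine which copies its own description is due to von Neumann \cite{vN}, and the combination of self-simulation with error correction to G\'acs \cite{Ga}. Lemma \ref{l.product} is a product formula in the style of Suzuki \cite{Su}, and the rounding in Section \ref{s.approx} is sigma-delta quantization \cite{DD}.

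\medskip
\textit{Organization of the article:} Section \ref{s.prelim} fixes the conventions. In Section \ref{s.approx} we approximate any map by a word in eight generators, and in Section \ref{s.noise} we make such words insensitive to errors. Section \ref{s.model} describes the geometry of $F$ and Section \ref{s.machine} makes $F$ reproduce itself. The renormalization estimate is proved in Section \ref{s.renorm}, and the results above in Section \ref{s.proof}.

\section{Preliminaries}\label{s.prelim}

\subsection{Sizes}
All objects depend on a large integer $n$. Constants $\nu,\mu,r,\eta,\kappa$ are fixed before $n$, in this order. The letter $C$ denotes \emph{absolute} constants, independent of all of them. Constants implicit in $O(\cdot)$ may depend on everything except $n$.

\begin{itemize}
\item An object is \emph{bounded} if it is $O(1)$ in every $C^k$ norm.
\item A quantity is \emph{mild} if it is $O(n^{c\eta})$ with $c$ independent of $\eta$ and $\kappa$. We take $\eta$ so small that the finitely many mild bounds we use are at most $n^{1/10}$.
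\item A function has \emph{bandwidth} $b$ if its $k$-th derivatives are $O(b^k)$ for all $k\geq0$.
\item A map $\psi$ has \emph{distortion} $b$ if the $k$-th derivatives of $D\psi$ and $(D\psi)^{-1}$ are $O(b^{k+1})$ for all $k\geq0$. Distortions multiply under composition.
\item $f\approx g$ means $\|f-g\|_{C^\kappa}=O(n^{-\kappa})$.
\end{itemize}

Each relation $\approx$ below can be achieved for any prescribed $\kappa$, by raising the order of some expansions. This affects implicit constants, but no exponent of $n$ in a length or a distortion. Errors of this kind therefore remain negligible in all our compositions.

\subsection{Gates, words and noise}
Let $B_\rho\subset\R^2=\mathbb C$ be the closed disk of radius $\rho$ and $\D=B_7$. A \emph{gate} is the time one map $\exp V$ of a smooth vector field supported in $\Int\D$. It has \emph{complexity} $b$ if $D^kV=O(b^{k-1})$ for $k\geq1$, and it is \emph{bounded} if $V$ is. A diffeomorphism which is compactly isotopic to the identity is a finite product of gates, because these diffeomorphisms form a simple group \cite{Th}. In an open disk this covers every compactly supported diffeomorphism \cite{Sm1}. We write $h_d(z)=d\,h(z/d)$.

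A \emph{word} $w=g_l\cdots g_1$ is a sequence of gates, and also denotes their composition. Its \emph{partial products} are the maps $g_j\cdots g_1$. If each $g_j$ is replaced by $g_j\circ(\id+e_j)$, then to first order $w$ becomes $w\circ(\id+e(w))$, where
$$e(w)=\sum_j(g_{j-1}\cdots g_1)^*e_j,\qquad \psi^*e=(D\psi)^{-1}\,e\circ\psi .$$
We call $e(w)$ the \emph{noise} of $w$. If $e_j=g_j^*Y_{j+1}-Y_j$, the sum telescopes to $w^*Y_{l+1}-Y_1$. Such a noise only reflects changes of coordinates.

We denote by $\cP_m$ the space of polynomial vector fields of degree at most $m$, and by $j^m$ the Taylor polynomial of degree $m$ at $0$.

\subsection{Two lemmas}

\begin{lemma}\label{l.product}
Let $w(s)$ be a word in flows $\exp(\pm sV_i)$ such that formally $w(s)=\exp(s^lA+O(s^{l+1}))$. For every $p$, some product of words $w(2^is)^{\pm1}$ is formally equal to $\exp(cs^lA+O(s^p))$. The positive integer $c$ and the pattern of the product depend only on $l$ and $p$.
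\end{lemma}

\begin{proof}
If $w(s)=\exp(cs^lA+s^kZ+O(s^{k+1}))$ with $k>l$, then
$$w(s)^{2^k}w(2s)^{-1}=\exp\big((2^k-2^l)cs^lA+O(s^{k+1})\big).$$
We conclude by induction on $k$.
\end{proof}

We use this for sums ($l=1$) and for sums of simple or double brackets ($l=2,3$). Suppose that $\sum\|V_i\|_{C^k}=O(b^{k+1})$, the fields being counted with multiplicity, that $b$ is a positive power of $n$, and that $s\leq b^{-3}$. By Taylor's formula in $s$, the remainder is $O((sb^2)^pb^k)$ in $C^k$. So the formal identity holds in the sense of $\approx$ when $p$ is large.

\begin{lemma}\label{l.null}
For every $m$ and every large $k$, there are orientation preserving embeddings $\phi_1,\dots,\phi_k:\D\to\R^2$ with disjoint images such that $\sum\phi_i^*X=0$ for all $X\in\cP_m$.
\end{lemma}

\begin{proof}
Let $q\geq2$ and let $X'\neq0$ be a smooth field on $\D$. In a flow box where $X'$ is constant, take $q$ small similarities with the same ratio, disjoint images and angles $2\pi i/q$. The sum of the pull-backs of $X'$ vanishes.

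Suppose that a family $(\phi_i)$ kills the first few vectors of a basis of $\cP_m$, and let $X$ be the next one. Apply the above to $X'=\sum\phi_i^*X$ (if $X'=0$, take any $q$ disjoint embeddings) and form all the compositions. The new family also kills $X$. We obtain in this way families of size $q^{\dim\cP_m}$. The sizes for $q=2$ and $q=3$ are coprime, and a union of distant translates of such families is again one.
\end{proof}

\section{Approximation of a gate by a word}\label{s.approx}

Fix a cutoff $\zeta$, equal to $1$ on $[0,1]$ and to $0$ beyond $2$. With $R(z)=iz$, put
$$X_0=\zeta(|z|)\,\mathrm{Re}(z)R,\qquad X_{1,2}=\zeta(|z|/3)\,\partial_{1,2},\qquad\Theta=\zeta(|z|/3)\,|z|^2R .$$

\begin{proposition}\label{p.approx}
There is an absolute integer $C_0$ such that the following holds with $\tau=n^{-C_0}$. Let $n^\eta\leq b\leq n$, let $1/n\leq d\leq1/14$, and let $h$ be a gate of complexity $b$. There is a word $\approx h_d$, of length at most $n^C$, in the eight gates $\exp(\pm\tau X_i)$, $\exp(\pm\tau\Theta)$. Its partial products have distortion $n^C$ on the plane. In the coordinate $z/d$, on any fixed bounded set, they have bounded values and distortion $b^C$.
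\end{proposition}

\begin{proof}
Write $h_d=\exp V$ and $\delta=d/b^2$. Take a bump function $\chi\geq0$ supported in $(1/2,1)$ and put
$$G_l=\chi(|z|^2/\delta^2)\,\mathrm{Re}(i^lz)R,\qquad l=0,1 .$$
The Fourier transforms of $G_0,G_1$ are the columns of a matrix $\delta^4\mathbf G(\delta\,\cdot)$. The matrix $\mathbf G(0)$ is invertible, since $\int G_0$ is vertical, $\int G_1$ is horizontal, and neither vanishes.

Apply to $V$ the differential operator whose symbol is a high order Taylor polynomial of $\delta^{-4}\mathbf G(\delta\,\cdot)^{-1}$. This gives functions $a_0,a_1$ supported in $B_{7d}$. We have $V\approx G_0*a_0+G_1*a_1$, because each order gains a factor $\delta b/d=1/b$. Replace the convolutions by Riemann sums of mesh $n^{-5}\leq\delta/n^2$. Then $V$ is $\approx$ a sum of at most $n^C$ fields $aG_l(\cdot-w)$, with $|a|\leq n^C$ and $w\in n^{-5}\Z^2\cap B_{7d}$.

We now make the coefficients integral. Note that
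$$\exp(k\Theta/n)^*X_0=\zeta(|z|)\,\mathrm{Re}\big(e^{ik|z|^2/n}z\big)R .$$
Let $c$ be the integer of Lemma \ref{l.product} for sums. Let $\gamma$ be the $2\pi n$-periodic function equal to $c^{-1}a\,i^l\chi(I/\delta^2)$ on $[0,\pi n]$ and such that $\gamma(-I)=\overline{\gamma(I)}$. It vanishes near $0$, so $\gamma=(e^{iI/n}-1)^p\gamma_1$ with $\gamma_1$ smooth. The Fourier coefficients of $\gamma_1$ are real, and negligible at frequencies beyond $b\delta^{-2}$.

Round these coefficients to the nearest integers. On $|I|\leq4$ this changes $\gamma$ by $O(n^{-p+C(k+1)})$ in $C^k$, which is negligible for $p$ large. The new $\gamma$ is a trigonometric polynomial with integer coefficients, which differ from the old ones by at most $2^p$. Therefore
$$V\approx c\sum_iq_i\,A_i^*X_0,\qquad q_i\in\Z,\qquad\sum_i|q_i|\,\|A_i^*X_0\|_{C^k}=O(n^{C(k+1)}).$$
Here $A_i$ is a translation by some $-w$, made of flows of $X_1$ and $X_2$, followed by $\exp(s\Theta)$ with $s\in n^{-1}\Z$ and $|s|\leq2b\delta^{-2}$.

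Nothing so far involves $\tau$. Take $C_0$ large and apply Lemma \ref{l.product} to the words $A_i^{-1}\exp(\tau X_0)A_i$. We get a word $\approx\exp(\tau V)$, which we repeat $1/\tau$ times. A partial product consists of some $\exp(j\tau V)$, maps close to the identity, and a part of one $A_i$. In the coordinate $z/d$ the translation in $A_i$ is bounded and the twist has strength $|s|d^2\leq2b^5$. The estimates follow.
\end{proof}

\section{Words which are insensitive to noise}\label{s.noise}

An \emph{alphabet} $\cG$ is a set of $O(1)$ gates $\exp(\tau V)$ with $V$ bounded, which contains the identity $1$ and is closed under inversion. Its elements are \emph{letters}. We first suppose that the error of a letter $g$ is the same field $e_g$ at each occurrence. No relation is assumed between $e_g$, $e_{g^{-1}}$ and $e_1$. Put $\|e\|=\max_g\|e_g\|_{C^{r_0}(B_1)}$.

\begin{proposition}\label{p.round}
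For every $q$ there are $r_0=r_0(q)$, an alphabet $\cG$, an integer $\ell_1\leq n^C$, and a linear map $e\mapsto Y(e)$ of norm at most $n^C$ into polynomial fields of bounded degree, with the following property. Every bounded gate $h$ has a word $\sigma(h)$ of length $\ell_1$ in $\cG$ such that:
\begin{enumerate}
\item $\sigma(h)\approx h_{1/n}$, and the partial products have distortion $n^C$;
\item for every partial product $\psi$, the map $z\mapsto\psi(z/n)$ sends $B_9$ into $B_{1/2}$; up to mild factors, in each $C^k$, its differential is $O(1/n)$ and the inverse of its differential is $O(n^C)$;
\item in the coordinate $nz$, $\ \|e(\sigma(h))-(h^*Y-Y)\|_{C^{r_0}(B_9)}\leq n^{-q}\|e\|$.
\end{enumerate}
\end{proposition}

A \emph{test word} is a word of length $O(1/\tau)$ which is $\approx\id$ on $B_{1/2}$, and whose partial products are $O(\tau)$-close to the identity in each $C^k$. We first show that any linear function of the noise of a test word can be produced. We then show that a few test words detect all the noise that matters.

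\begin{lemma}\label{l.feedback}
Given $m$ and $p$, the following holds if $r_0$ is large. Let $\cT:\cP_m\to\cP_m$ be linear of norm $O(\tau^{-2})$. After adding $O(1)$ letters to the alphabet, every test word $u$ has a word $u_\cT\approx\id$ such that
$$j^me(u_\cT)=\cT j^me(u)+O(n^{-p})\|e\| .$$
Its length is at most $n^C$ and does not depend on $\cT$. Its partial products have distortion $n^C$. Near $0$ they are bounded, they move $0$ by $o(1)$, and their inverse differentials are $O(n^C)$ in every $C^k$.
\end{lemma}

\begin{proof}
Let $m'>m$. Choose a finite set of points on which no non zero polynomial of degree at most $m'$ vanishes. Choose a finite set of matrices of positive determinant, stable under $A\mapsto-A$, whose inverses span all $2\times2$ matrices. Let $(z_a,A_a)$ run through all the pairs. For fields $Z_a\in\cP_{m+1}$ vanishing at $0$, consider the germs
$$\phi_a(z)=z_a+\vartheta A_a\exp(Z_a)(z).$$
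Define $\mathcal L(Z,\vartheta)\in\mathrm{Hom}(\cP_{m'},\cP_m)$ by
$$X\longmapsto\vartheta\sum_aj^m\phi_a^*X=\sum_aj^m\exp(Z_a)^*\big(A_a^{-1}X(z_a+\vartheta A_a\,\cdot)\big).$$
It is smooth in $(Z,\vartheta)$, and vanishes at $(0,0)$ by symmetry. There, its derivative in the direction $Z$ is $X\mapsto-\sum_aDZ_a\,A_a^{-1}X(z_a)$. The image of this derivative contains every operator $X\mapsto X^i(z_a)\,\partial_1Z$, where $X^i$ is a component of $X$. These operators span, so the derivative is onto. By the implicit function theorem, for $\vartheta$ small, every small operator $\mathcal L_0$ equals $\mathcal L(Z,\vartheta)$ for some $Z=O(\vartheta+\|\mathcal L_0\|)$.

Take $\rho=n^{-1/(3m)}$, and $\vartheta$ comparable to $\tau^3$ with $\log\vartheta\in\Z$. Let $\mathcal L_0$ be $\vartheta\,\cT j^m$ written in the coordinate $z/\rho$; its norm is $O(\tau\rho^{-m})$. Then return to the coordinate $z$, that is, replace $\phi_a$ by $\rho\,\phi_a(\cdot/\rho)$. The fields $Z_a$ become $O(\tau\rho^{-2m})$, so they are bounded. Since $\phi_a(0)=O(\rho)$, Taylor's formula gives, for every $X$ of class $C^{m'+1}$ near $0$,
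\begin{equation}\label{e.frames}
j^m\sum_a\phi_a^*X=\cT j^mX+O(\vartheta^{-1}\rho^{m'-m})\|X\|_{C^{m'+1}} .
\end{equation}

Near $0$, the map $\phi_a$ is a product of $O(1)$ time one maps of bounded fields and of $|\log\vartheta|$ homotheties of ratio $\exp(-1)$. Cut these fields off inside $B_{1/2}$ and add their time $\pm\tau$ maps to the alphabet. Then $\phi_a$ is a word. Let $\phi_a^{-1}$ be the reversed word of inverse letters.

For a word $w\approx\id$ on $B_{1/2}$, put $[w]_\cT=\prod_a\phi_a^{-1}w\,\phi_a$. Near $0$ its noise is $s_\cT+\sum_a\phi_a^*e(w)$, where $s_\cT$ is the noise of $[\emptyset]_\cT$. Make the same construction for the operators $0$ and $-I$, and set
$$u_\cT=[u]_\cT\,[u^{-1}]_0\,\big[\,[\emptyset]_\cT[\emptyset]_0[\emptyset]_{-I}\,\big]_{-I}.$$
This word is $\approx\id$ on the whole plane, because $u$ commutes with the $\phi_a$ up to negligible errors. By \eqref{e.frames}, the $m$-jet of its noise is that of
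$$s_\cT+\cT j^me(u)+s_0+s_{-I}-(s_\cT+s_0+s_{-I}),$$
up to $O(n^C\rho^{m'-m})\|e\|$. It remains to take $m'$ large and $r_0>m'$. A partial product involves at most two unfinished words $\phi_a$, which gives the last assertions.
\end{proof}

Let $\cE$ be the Euler field. Choose a basis $\mathcal V$ of $\cP_3$, made of homogeneous fields with integer coefficients, which contains $\cE$ and the germs of $X_0,X_1,X_2,\Theta$. Extend its elements from $B_1$ to fields supported in $\Int\D$, using the given extensions for these four.

Our test words $u_i$ are the letter $1$, the words $g^{-1}g$ for $g=\exp(\tau V)$ with $V\in\mathcal V$, and one word for each pair $V,V'\in\mathcal V$ with $V\in\{\partial_1,\partial_2,\cE\}$. To define the latter, write $[V,V']=\sum a_UU$ on $B_1$, with $U\in\mathcal V$ and $a_U$ rational. Lemma \ref{l.product} gives words $w\approx\exp(c\tau^2[V,V'])$ and $w'\approx\exp(c'\tau\sum a_UU)$. We take $w^{c'/\tau}(w')^{-c}$.

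\begin{lemma}\label{l.rigid}
Given $m_1$ and $p$, the following holds if $m$ and $r_0$ are large. There are a polynomial field $Y=Y(e)$ and operators $\cT_{g,i}$, all linear of norm $O(\tau^{-2})$, such that for $g=1$ and for $g=\exp(\pm\tau V)$, $V\in\mathcal V$,
$$j^{m_1}\big(e_g-(g^*Y-Y)\big)+\sum_i\cT_{g,i}\,j^me(u_i)=O(n^{-p})\|e\| .$$
\end{lemma}

\begin{proof}
All the maps involved are $O(\tau)$-close to the identity. So we may replace $e$ by a Taylor polynomial and compute with jets, modulo a high power of $\tau$. Each operation below loses a number of orders which depends only on that power. Write $\equiv$ for equality modulo linear functions of the jets of the $e(u_i)$.

We have $e_1\equiv0$. Using the words $g^{-1}g$, we may assume that the perturbed $g^{-1}$ is the inverse of the perturbed $g$. In a test word this costs a factor $O(1/\tau)$. The equation
$$e_{\exp(\tau V)}=\int_0^\tau\exp(sV)^*\,\dot V\,ds$$
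is solved by a series $\dot V=\tau^{-1}(1+O(\tau\,\mathrm{ad}V))\,e_{\exp(\tau V)}$. It means that the perturbed letter is $\exp(\tau(V+\dot V))$ to first order. The identities of Lemma \ref{l.product} hold for the perturbed fields as well. Differentiating them and dividing by $\tau$, we get from the remaining test words
$$[\dot V,V']+[V,\dot V']\equiv\sum a_U\dot U .$$

These relations are preserved when we subtract $[V,Y]$ from each $\dot V$, which amounts to subtracting $g^*Y-Y$ from each $e_g$. The relation for $(\partial_1,\partial_2)$ lets us choose $Y$, by integration, so that $\dot\partial_1\equiv\dot\partial_2\equiv0$. Those for $(\partial_i,\cE)$ then show that $\dot\cE$ is $\equiv$ a constant field. We remove it by adding a constant to $Y$.

Let $V$ have degree $k\geq1$, and suppose that $\dot U\equiv0$ in lower degrees. The relations for $(\partial_i,V)$ show that $\dot V$ is $\equiv$ a constant field. The relation for $(\cE,V)$ then reads $-\dot V\equiv(k-1)\dot V$. So $\dot V\equiv0$.
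\end{proof}

\begin{proof}[Proof of Proposition \ref{p.round}]
For $g$ as in Lemma \ref{l.rigid}, put $\hat g=g\prod_i(u_i)_{\cT_{g,i}}$. These words have the same length and $\hat g\approx g$. The field $R_g=e(\hat g)-(\hat g^*Y-Y)$ is $O(n^C)\|e\|$ in $C^{r_0}$ near $0$, and its $m_1$-jet is $O(n^{-p})\|e\|$. So in the coordinate $nz$, on bounded sets, its $C^{r_0}$ norm is $O(n^C(n^{-p}+n^{-m_1}))\|e\|$.

Apply Proposition \ref{p.approx} to $h$ with $d=1/n$ and $b=n^\eta$. Pad the word with letters $1$ up to a fixed length $n^C$, and replace each letter $g$ by $\hat g$. This is $\sigma(h)$. Items (1) and (2) follow from Proposition \ref{p.approx} and Lemma \ref{l.feedback}. In the noise, the terms $\hat g^*Y-Y$ telescope. What remains is a sum of $n^C$ fields $R_g$, pulled back by maps of mild distortion in the coordinate $nz$. This gives (3) if $p,m_1\geq q+C$.
\end{proof}

Letters are bounded gates, so $\sigma$ can be applied letter by letter and iterated. Given $\nu$, take $\mu=C\nu$ with $C$ large, and $q=2\mu$. Put
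$$\Sigma=\sigma^\nu,\qquad\ell=\ell_1^\nu,\qquad Q=8\ell\,n^\mu\leq n^{2\mu}.$$
Then $\Sigma(h)\approx h_{n^{-\nu}}$ has length $\ell$, and its partial products have distortion $n^{C\nu}\leq Q$. From now on we measure sizes in powers of $Q$, and \emph{moderate} means of distortion $Q^C$ on the plane.

We now let the errors vary in time. A \emph{slow noise of size $\eps$} is a periodic family $e(j)=(e_g(j))_{g\in\cG}$, $j\in\Z$, whose finite differences in $j$ of each order $k\leq\nu$ have norm at most $\eps Q^{-2k}$.

\begin{proposition}\label{p.slow}
For such a noise there are polynomial fields $Y(j)=O(Q\eps)$, of bounded degree and with the same period, with the following property. If $h$ is a bounded gate and $\Sigma(h)$ is executed at the times $j,\dots,j+\ell-1$, then its noise, in the coordinate $n^\nu z$, is
$$h^*Y(j+\ell)-Y(j)+O(Q^{-\nu}\eps)\qquad\text{in }C^0(B_9).$$
\end{proposition}

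\begin{proof}
Let $e'_h(j)$ be the noise of $\sigma(h)$ executed from time $j$, minus $h^*Y(e(j+\ell_1))-Y(e(j))$, in the coordinate $nz$. Freezing the errors at time $j$ gives
$$\|e'_h(j)\|_{C^{r_0}(B_9)}\leq n^{-q}\|e(j)\|+n^C\max_{0\leq i\leq\ell_1}\|e(j+i)-e(j)\| .$$
The map $e\mapsto e'$ is linear and commutes with time shifts, so the same bound holds for finite differences. Hence $(e'_g)_{g\in\cG}$ is slow of size $O(\eps/Q)$, with one order of differences fewer.

Regard each $\sigma(g)$ as a letter with error $e'_g$, and repeat. Each of the $\nu$ rounds spans a time at most $\ell$, and $n^C\ell\leq Q$, so each gains a factor $O(1/Q)$. The terms subtracted in one round telescope in the following ones. We take for $Y(j)$ the sum of the $\nu$ fields obtained.
\end{proof}

\section{The geometric model}\label{s.model}

Fix coordinates $(\theta,v)\in\T\times[-100,100]$ on an annulus inside $B_{1/2}$, so that $\A\subset\D$. Let $N$ be a power of $Q$ with an absolute exponent, chosen in Section \ref{s.machine}. Put $\xi=N\theta$ and $\lambda=n^{-2\nu}$. For $j\in\Z/N\Z$, the \emph{cell} $j$ is the square $|x|,|y|\leq50$ in the coordinates
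$$x=N(\xi-j),\qquad y=Nv .$$
Our map is
$$F=O\circ K\circ J\circ S\circ O^{-1}.$$
Here $J$ acts on each cell $j$ by a letter $g_j$, and is the identity elsewhere. The letters are chosen in the next section. We now define $K$, $O$ and $S$, which do not depend on them.

\subsection{The rotation and the zoom}
The map $K$ is $(\theta,v)\mapsto(\theta,k_\theta(v))$ followed by $\theta\mapsto\theta+\zeta(|v|)/N$. Here $k_\theta$ is a fixed smooth family of diffeomorphisms supported in $|v|<2$. Each is the identity on $[-\frac14,\frac14]$, has derivative at most $1$ on $[-1,1]$, and maps $[-1,1]$ into $[-\frac23,\frac23]$. Moreover:
\begin{itemize}
\item near $\theta=0$, it is the identity on $[-\frac12,\frac12]$;
\item near $\theta=\frac12$, it is independent of $\theta$ and maps $[-1,1]$ onto $[-\frac23,\frac23]$;
\item near $\theta=\frac34$, it maps $[-1,1]$ into $[-\frac13,\frac13]$.
\end{itemize}
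So $K$ translates each cell onto the next one, and sends $\A$ into $\A'=\T\times[-\frac23,\frac23]$.

Fix a vector field on $\T$ whose only zeros are a source at $a$ and a sink at $a+\frac12$, and which is linear within $\frac1{10}$ of each. Let $Z_a$ be its flow, at the time which multiplies $\theta-a$ by $N/100$ near $a$. We let $Z_a$ act on $\theta$ for $|v|\leq3$ and cut it off beyond. Put $O=Z_{1/2}$. The sectors
$$\Gamma_i^s=\A\cap O\big\{|\xi-\tfrac N2-i-\tfrac12|\leq\tfrac s{20}\big\},\qquad i=-1,0,1,\quad s=1,2,3,$$
do not depend on $n$. We write $\Gamma_i=\Gamma_i^1$. Over $\Gamma_{-1}^3$ and $\Gamma_0^3$, for all $v$, the map $F$ coincides with a fixed diffeomorphism $F^\flat$ which commutes with the rotations. It sends $\Gamma_i^s$ onto $\Gamma_{i+1}^s\cap\A'$.

\subsection{The transition map}
Let $\cC=\T\times[-1,1]$ be the cylinder with coordinates $(\xi\bmod1,v)$. It contains the bands $I^s=\{|\xi-\frac12|\leq\frac s{20}\}$ and the disk $\iota(B_9)$, where $\iota(z)=z/100$.

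Cut the annulus $\iota(\A)$ inside $\iota(\Gamma_0)$. Lead the two ends out of $\iota(\D)$ side by side, staying over $\Gamma_0$ while in $\iota\{|v|\leq2\}$. Then join them around $\cC$, crossing $I^3$ once. We get a fixed essential embedding $\Phi$ of a neighborhood of $\A$ into $\{|v|<\frac14\}\subset\cC$. It equals $\iota$ outside a smaller sector in $\Gamma_0$. The embedding
$$\Phi_1=(\iota F^\flat\iota^{-1})\circ\Phi\circ(F^\flat)^{-1}$$
of a neighborhood of $\A'$ equals $\iota$ outside a smaller sector in $\Gamma_1$. Checking separately on $\Gamma_0$ and on its complement, we find
\begin{equation}\label{e.cut}
(\iota F\iota^{-1})\circ\Phi=\Phi_1\circ F\quad\text{on }\A .
\end{equation}

Extend $\Phi_1^{-1}$, from a neighborhood of $\Phi_1(\A')$, to an embedding of $\{|v|\leq\frac13\}$ into $\Int\A$ which sends the part in $I^3$ into $\Int\Gamma_1$. Compose it with $\Phi$. By isotopy extension we get a fixed diffeomorphism $G$ of $\cC$, isotopic to the identity with support in $|v|<\frac12$, such that
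\begin{equation}\label{e.G}
\begin{gathered}
G=\Phi\Phi_1^{-1}\text{ near }\Phi_1(\A'),\qquad G\{|v|\leq\tfrac13\}\subset\Phi(\Int\A),\\
G\big(I^3\cap\{|v|\leq\tfrac13\}\big)\subset\Phi(\Int\Gamma_1).
\end{gathered}
\end{equation}
Let $D_0,D_1$ be disjoint closed disks which are small neighborhoods of the closures of the two components of $\A'\setminus(\Gamma_0\cup\Gamma_1)$. Then $G=\id$ near $\iota(D_0)$ and $\iota(D_1)$.

\subsection{The map $S$}
On the strip $\R\times[-1,1]$, let $T$ be the translation $\xi\mapsto\xi+1$. Let $\tilde G$ be the lift of $G$ which is the identity for $|v|\geq\frac12$. For a large fixed $k$, choose a diffeomorphism $H$ of the strip which equals $\id$ on $\{\xi\leq0.2\}$, equals $T^{-k}\tilde G$ on $(T^{-k}\tilde G)^{-1}\{\xi\geq0.8\}$, and acts only on $\xi$ for $|v|\geq\frac12$.

The map $S_*=T^{-1}HTH^{-1}$ is the identity for $|\xi|\geq0.8$. We extend it with support in $\{|\xi|<0.9,\ |v|<2\}$. In the strip, every orbit of $TS_*=HTH^{-1}$ crosses from left to right, and the induced transition map of $\cC$ is $G$.

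In particular, the disk $\iota(D_i)$ makes a number $k_i$ of \emph{stops} in the rectangle $\mathcal R=(0.2,0.8)\times(-\frac12,\frac12)$, and then arrives at $T\iota(D_i)$. All the stops are disjoint, and $k_i-k$ does not depend on $k$. We choose $k$ so that Lemma \ref{l.null}, with $m=\nu$, provides families $(\phi_{i,l})_{l\leq k_i}$ for $i=0,1$. We translate them so that all the images are disjoint. Two more maps adjust the scales.

\begin{itemize}
\item $\Xi$ is the flow, at a time $O(\log n)$, of a fixed radial field which is supported in the disk of radius $\frac1{10}$ about $(0,0)$ and linear on $\iota(B_9)$. It sends the point $\lambda z$ of the cell $0$ to $\iota(z)$, for $z\in B_9$.
\item $\Upsilon$ is supported in $\mathcal R$. It is a fixed diffeomorphism followed by the flow, at a time $O(\log n)$, of a fixed field with a linear sink $p_0$. It turns the stops, parametrized by a neighborhood of $D_i$, into the embeddings $p_0+\varrho\,\phi_{i,l}$. The number $\varrho=Q^{-C}$ is fixed in Section \ref{s.renorm}.
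\end{itemize}
Finally, put
$$S=(T^{-1}\Upsilon T)\circ\Xi^{-1}S_*\,\Xi\circ\Upsilon^{-1}.$$

\begin{lemma}\label{l.ideal}
Let $j_0=N/8$. Suppose that $g_{j_0-1}\cdots g_0\approx\id$ and $g_{N-1}\cdots g_{j_0}\approx F_\lambda$. Then every orbit of $KJS$ in $\A$ turns around $\A$, and each lap takes $N+O(1)$ steps.

Identify the fundamental domain $|\xi-j_0|\leq\frac12$ with $\cC$ by means of $\Xi$. Then the return map is $\approx G\circ\pi\circ\iota F\iota^{-1}$, where $\pi$ preserves $\xi$, takes values in $\{|v|\leq\frac13\}$, and is the identity for $|v|\leq\frac14$. In the chart $\Phi$, the return map is $\approx F$.
\end{lemma}

\begin{proof}
The map $\Upsilon$ conjugates $KJS$ to $KJ\,\Xi^{-1}S_*\Xi$. Conjugate further by the product of the copies of $\Xi$ at all the cells. This product commutes with $K$, and its factors at the cells $j\neq0$ commute with $S_*$. We obtain $KJ'S_*$, where $J'$ acts by the rescaled letters.

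During a lap, the letters produce $\iota F\iota^{-1}$, the maps $k_\theta$ produce $\pi$, and the passage through $\theta=0$ produces $G$. The last assertion follows from \eqref{e.cut} and \eqref{e.G}.
\end{proof}

\section{A map which reads its own word}\label{s.machine}

Say that a plane map, possibly depending on a parameter, is \emph{regular} if its derivatives of positive order in all the variables are mild, and if all the derivatives of its inverse differential are $Q^C$ times mild. Here $C$ does not depend on the order. Pulling back by a regular map multiplies $C^r$ norms by at most $Q^C$.

\begin{proposition}\label{p.machine}
There are powers $P,L$ of $Q$ with absolute exponents, letters $g_j$ for $j$ modulo $N=PL$, and words
$$W_1\approx KJSO^{-1},\qquad W_2\approx O$$
in bounded gates, of length at most $Q^C$ and with moderate partial products, which have the following properties.
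\begin{enumerate}
\item Group the cells into $L$ \emph{lines} of $P$ cells, and the lines into \emph{blocks} of $\ell$ lines. Each block carries a bounded gate $h$, and its lines carry the successive letters of $\Sigma(h)$. If the line $i$ carries $\gamma_i$, then its cells spell
$$\Sigma(1)\cdots\Sigma(1)\,\Sigma(\gamma_i)\,\Sigma(1)\cdots\Sigma(1),$$
with $\Sigma(\gamma_i)$ in the middle. Apart from identities, the blocks spell $W_1$ in $\frac18<\theta<\frac38$, then $W_2$ in $\frac58<\theta<\frac78$, and nothing else.
\item In the subword which represents $KJ$, each gate is of one of two types. On the cell $j=iP+c$, $0\leq c<P$, the partial product which precedes it is
$$\approx\psi_{g_j}(j/Q^2;x,y)\quad\text{(type I)}\qquad\text{or}\qquad\approx\psi_{\gamma_i,c}(i/Q^2;x,y)\quad\text{(type II)}.$$
The families $\psi$ are defined for all the letters, regular, and periodic in the parameter.
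\end{enumerate}
\end{proposition}

By (1), a block acts as $h_\lambda$ up to negligible errors. So the hypothesis of Lemma \ref{l.ideal} holds.

\subsection{Pieces and signals}
An \emph{ordinary piece} is a product of $O(\log n)$ gates of complexity at most $P^3$, supported in $B_{1/2}$. We expand each of these gates by Proposition \ref{p.approx}, with $P^3$ in place of $n$, with $d=1/14$, and with $b$ the larger of $n^\eta$ and its complexity. So all ordinary pieces are words of length at most $P^C$ in the same eight bounded gates.

The maps $K$, $S$ and $O^{\pm1}$ are ordinary pieces. So is a dilation $\Delta_\delta$, equal to $(\theta,v)\mapsto(\theta,\delta v)$ on $|v|\leq90$, for $Q^{-C}\leq\delta\leq1$, and so is its inverse. There will be only one other piece, the tape, together with its inverse.

A function $a:\T\to[-10,10]$ is a \emph{signal} if some concatenation of $O(1)$ pieces, with moderate partial products, is $\approx(\theta,v+a(\theta))$ on $|v|\leq60$. The signal is \emph{$k$-slow} if on this strip the partial products are regular in the variables $(k\theta,v)$. A function of bandwidth $b\leq P^3$ is a $b^C$-slow signal: conjugate the gate $\exp(\delta a\,\partial_v)$, suitably cut off, by $\Delta_\delta$ with $\delta=b^{-C}$.

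\begin{lemma}\label{l.signal}
Let $a_i$ be $O(1)$ functions, each a signal or a sum or difference of two signals. Let $f_i$ be compactly supported functions of bandwidth $b\leq Q^C$ such that $|\sum f_i(a_i)|\leq10$. Suppose that the maps $\exp(\pm sf_i(v)\partial_v)$ are pieces, for a suitable $s=Q^{-C}$. Then $\sum f_i(a_i)$ is a signal.

If moreover these pieces have partial products of distortion $b^C$, and if the $a_i$ have bandwidth $k'$ and are built from $k$-slow signals of bandwidth $k'$, then the new signal is $\max(k,k'b^C)$-slow.
\end{lemma}

\begin{proof}
Let $A_{i,l}$ be $\Delta_{l\delta}$ followed by the word of $a_i$, for $1\leq l\leq p$, and put $c_l=(-1)^{l-1}\binom pl$. For $\delta=Q^{-C}$ small and $p$ large, we have on $|v|\leq80$
$$\sum_{i,l}l\,c_l\,A_{i,l}^*(f_i\partial_v)=\delta^{-1}\sum_{i,l}c_l\,f_i(a_i+l\delta v)\,\partial_v\approx\delta^{-1}\sum_if_i(a_i)\,\partial_v ,$$
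since the error is a finite difference of order $p$. Choose $s$ so small that Lemma \ref{l.product} applies, on the whole plane, to the words $A_{i,l}^{-1}\exp(sf_i\partial_v)A_{i,l}$. We get a shear by $(cs/\delta)\sum f_i(a_i)$, which we conjugate by $\Delta_{cs/\delta}$.

The completed conjugates are close to the identity, so the partial products are moderate. On the strip, the completed conjugates depend on $\theta$ only through the functions $a_i$. The piece $\exp(sf_i\partial_v)$ is applied at points $(\theta,a_i(\theta)+O(\delta))$. The derivatives of these points in $(k'b^C\theta,v)$ are small enough to compensate its distortion. This gives the last assertion.
\end{proof}

Since $4aa'=(a+a')^2-(a-a')^2$, products of signals are signals. Each use of the lemma raises the exponent of $Q$ in the definitions of moderate and regular. The depth of nesting will be absolute, so these exponents remain absolute.

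Let $f$ be a $1$-periodic function of bandwidth $b\leq P^3$. A partition of unity gives
\begin{equation}\label{e.phase}
f(\varphi)=\sum_{i=0}^3f_i\big(\sin(2\pi\varphi-\tfrac{i\pi}2)\big)\,\chi_+\big(\cos(2\pi\varphi-\tfrac{i\pi}2)\big).
\end{equation}
Here $\chi_+$ is a fixed function equal to $0$ on $[-1,0]$ and to $1$ on $[\frac12,1]$, and $f_i$ has bandwidth $b$ and support in $|v|<\sqrt3/2$. So if $\cos2\pi k\theta$ and $\sin2\pi k\theta$ are signals, then $f(k\theta)$ is one too. Iterating with $f=\cos2\pi Q\varphi$ and $f=\sin2\pi Q\varphi$, we obtain:

\smallskip
$(*)$ \emph{if $k\leq L$ is a power of $Q$ and $f$ has bandwidth $Q^2$, then $f(k\theta)$ is a $kQ^C$-slow signal.}
\smallskip

By the last assertion of Lemma \ref{l.signal}, this exponent $C$ does not grow with the number of iterations. In particular it does not depend on $P$ or $L$. We now choose three powers of $Q$, in this order: $P$, with an exponent large compared with this $C$; then $M$, such that $M/(3Q)$ exceeds the length of any ordinary piece; then $L\geq M^C$ with $C$ large.

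\subsection{The tape}
The words $W_1,W_2$ will be concatenations of a mild number of pieces, numbered $p=1,2,\dots$. Divide $\{0,\dots,M-1\}$ into $Q$ equal segments. If the $p$-th piece is ordinary, write its word in the middle third of the $p$-th segment, with the symbols $1,\dots,8$. Fill all the other positions with the blank symbol $9$. Let $t_c$ be the symbol at position $c$, and put $t_c=0$ for $c\notin[0,M)$. Define
$$f_{\rm tape}(v)=\sum_ct_c\,\chi_0(Mv-c),$$
where $\chi_0$ is a fixed bump function, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)$.

Let $U$ be the vertical translation by $-1/M$, cut off beyond $|v|\leq3$. Put $U_0=\exp(s\chi_0(Mv)\partial_v)$; it is a bounded gate conjugated by $\Delta_{1/M}$. Then
$$\exp(\pm sf_{\rm tape}\,\partial_v)=U^{-M}\,(UU_0^{\pm t_{M-1}})\cdots(UU_0^{\pm t_0}).$$
The map $U^{-M}$ is an ordinary piece. The rest of this product, in its two versions, is the \emph{tape piece}. Its partial products have distortion $M^C$, so Lemma \ref{l.signal} applies to $f_{\rm tape}$.

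Thus $W_1$ and $W_2$ are sequences of \emph{instructions}. An instruction is one of the eight gates, or one of the eighteen words $UU_0^{\pm t}$ with $1\leq t\leq9$. It consists of $O(\log n)$ bounded gates.

A \emph{page} is a group of $Q$ lines. It has $Q/\ell$ blocks, which is enough to carry one instruction padded with identities. A page is \emph{active} if it starts at a multiple of $1/(Q^2M)$ in the coordinate $\theta$. Put $\theta_p=\frac14+p/Q$ for a piece of $W_1$, and $\theta_p=\frac34+p/Q$ for a piece of $W_2$. To the active page at $\theta_p+c/(Q^2M)$ we assign:
\begin{itemize}
\item the gate of symbol $t_c$, if the $p$-th piece is ordinary, $c$ lies in the $p$-th segment, and $t_c$ is not blank;
\item the word $UU_0^{\pm t_c}$, if the $p$-th piece is the tape piece of sign $\pm$ and $t_c\neq0$.
\end{itemize}
All the other pages are empty. This defines the letters $\gamma_i$ and $g_j$, and item (1) holds. It remains to write the resulting map $J$ as a concatenation of pieces, none of which depends on the symbols $t_c$, except the tape piece.

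\subsection{The map $J$}
Put $\varphi=L\theta+\frac1{4P}\bmod1$. The \emph{core} of a line is the set $|\varphi-\frac12|\leq\frac14$. Choose distinct codes $\langle g\rangle\in[0,1]$, evenly spaced, for the letters.

\smallskip
\textit{The letter of a line.} Let $a_0$ be a function of bandwidth $Q^2$, equal to $Q^2(\theta-\theta_p)$ for $|\theta-\theta_p|\leq2Q^{-2}$. The signal $f_{\rm tape}(a_0)$ equals $t_c$ on the active page at $\theta_p+c/(Q^2M)$.

For each instruction $h$, multiply a fixed function of this signal, which recognizes the symbol of $h$, by a cutoff of bandwidth $Q^3$, which selects the relevant pieces and segments. The cutoff need only vary where the symbols are blank (if $h$ is a gate) or zero (if $h=UU_0^{\pm t}$). So it does not depend on the $t_c$. We get an $M^C$-slow signal $\mathbf 1_h$ which, on active pages, is the indicator of the instruction $h$.

Next we select the active pages. Let $a^{(2)}$ have a period of $Q^2$ lines, and be equal to $1$ on the cores of the first page and to $0$ on the other cores. For $k\geq3$, let $a^{(k)}$ have a period of $Q^k$ lines. Let it be equal to $1$ on the first page, and to $0$ on the first page of each of the other $Q-1$ groups of $Q^{k-1}$ lines. These are signals by $(*)$. Their product $a$, over the $k$ such that $Q^k\leq L/(Q^2M)$, is on all the cores the indicator of the active pages.

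Let $b_h$ have a period of one page. On the core of each line, let it equal the code of the letter of this line in a page which carries $h$. Define $b_\emptyset$ likewise for an empty page. Let $\chi_1(\varphi)$ be a fixed bump function supported in the core and equal to $1$ for $|\varphi-\frac12|\leq\frac18$. Then
$$\Lambda=\chi_1(\varphi)\Big(b_\emptyset+a\sum_h\mathbf 1_h\,(b_h-b_\emptyset)\Big)$$
equals $\chi_1(\varphi)\langle\gamma_i\rangle$ on the whole line $i$. The signals $\Lambda$, $\cos2\pi\varphi$ and $\sin2\pi\varphi$ are $LQ^C$-slow. By the choice of $P$, they are $(N/Q^2)$-slow. We call them the \emph{outer signals}.

\smallskip
\textit{The letter of a cell.} On the cell $j=iP+c$, the value of $\cos2\pi\varphi$ is within $o(P^{-3})$ of $\cos(2\pi(c+\frac14)/P)$. These $P$ numbers are at mutual distances at least $P^{-2}$. Hence the value of
$$a_1=\cos2\pi\varphi+P^{-3}\Lambda$$
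determines $c$. In the middle of the line, which is the only place where $g_j$ depends on $\gamma_i$, it also determines $\gamma_i$. So there is a function $f_{\rm table}$ of bandwidth $P^3$, locally constant near these values, such that the signal $a_2=f_{\rm table}(a_1)$ equals $\langle g_j\rangle$ on the cell $j$.

\smallskip
\textit{Functions on the cells.} The functions $\sin2\pi\xi$ and $\cos2\pi\xi$ are functions of $\varphi$ of bandwidth $P$. We realize them as signals by a single use of \eqref{e.phase}.

Let $g$ be a letter, and let $\alpha(x)$ be supported in $|x|<10$ with mild bandwidth. Consider the function $\alpha_g$ equal to $\alpha(x)$ on the cells with letter $g$, and to $0$ elsewhere. It is the product of a fixed function of $a_2$, of $\chi_+(\cos2\pi\xi)$, and of a function $\hat\alpha(N\sin2\pi\xi)$, where $\hat\alpha$ has mild bandwidth. For this last factor, the piece required by Lemma \ref{l.signal} is a gate of mild complexity conjugated by $\Delta_{1/N}$. So the small multiples of $\alpha_g$ are signals.

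Conjugating by $\Delta_{1/N}$, we obtain the short time flows of $\alpha_g\partial_y$ on $|y|\leq60$. In the same way we obtain the flows of $\beta(y)\partial_x$ and $\beta(y)\partial_y$, for $\beta$ bounded and supported in $|y|<20$.

\smallskip
\textit{The letters themselves.} We have $J=\exp(\tau V)$, where $V$ is on each cell the field of its letter. Expand these fields in Fourier series in $x$. Then $V$ is $\approx$ a sum of a mild number of fields $\alpha_g\beta\,\partial_x$ and $\alpha_g\beta\,\partial_y$, with $\beta$ supported in $|y|<7$.

For $|y|\leq10$, the fields $\alpha_g\partial_y$ and $\alpha_gy\,\partial_y$ are brackets of $\alpha_g\partial_y$ with two fixed fields $\beta_1\partial_y$ and $\beta_2\partial_y$. Moreover,
$$[\alpha_g\partial_y,\,y\beta\,\partial_x]-[\alpha_gy\,\partial_y,\,\beta\,\partial_x]=\alpha_g\beta\,\partial_x,\qquad
[\alpha_g\partial_y,\,y\beta\,\partial_y]-[\alpha_gy\,\partial_y,\,\beta\,\partial_y]=2\alpha_g\beta\,\partial_y .$$
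So $V$ is $\approx$ a sum of double brackets. Lemma \ref{l.product}, with $l=3$ and $s=\tau^{1/3}$, gives a word $\approx J$; the integer $c$ is absorbed in the functions $\beta$. We realize each shear in this word by its own signal. A shear occurs only as the conjugator of a flow supported in $|y|<20$. So its behavior outside the strip cancels at once. The word is therefore $\approx J$ on the whole plane, and its partial products are moderate.

\subsection{End of the proof of Proposition \ref{p.machine}}
The definitions are not circular. The construction first gives the list of the pieces, and tells which of them are tape pieces. The ordinary pieces depend only on this list, on $K$, $S$, $O$, and on the substitution $\Sigma$. Their words then determine the symbols $t_c$, hence the letters, hence $J$ and $F$.

It remains to check item (2). We declare to be of type II the gates inside the pieces $\exp(\pm sf\partial_v)$, where $f$ is $f_{\rm table}$ or one of the functions $f_i$ used for $\sin2\pi\xi$ and $\cos2\pi\xi$.

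Stop the word between two pieces, outside the words of the outer signals. On the cell $j$, the map obtained is composed of dilations, of shears by the outer signals, of flows of mild complexity, and of the following three kinds of flows.
\begin{itemize}
\item The flow of $f_{\rm table}\partial_v$. It acts as a translation which depends only on $g_j$.
\item The flows of $f_i\partial_v$. The function $f_i(v)$ is a bounded smooth function of $v$ and of $P\arcsin v$, periodic in the latter. It is evaluated within $O(\delta)$ of $\sin(2\pi\varphi-i\pi/2)$. At this point $P\arcsin v$ equals $\pm2\pi\xi$ up to a constant, and $2\pi\xi=2\pi x/N$ modulo $2\pi$. So these flows depend on $j$ only through $\varphi$, with bounded derivatives.
\item The flow of $\hat\alpha(Nv)\partial_v$. It is evaluated where $Nv$ is a bounded smooth function, so the conjugating dilation is linear there.
\end{itemize}
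Hence the map obtained is a regular function of $(x,y)$ and of the outer signals, which depends otherwise only on $g_j$. It is of type I, because the outer signals are $(N/Q^2)$-slow. The same then holds inside the words of the outer signals, by slowness, and inside the pieces of mild complexity, by Proposition \ref{p.approx}.

A piece of type II has partial products of distortion $P^C$. It is applied at a point whose coordinate $v$ is determined by $(\gamma_i,c,x,y)$, since $\Lambda=\chi_1(\varphi)\langle\gamma_i\rangle$. The index $i$ enters only through the term $i/L$ in $\theta$. The derivatives of this point in $(i/Q^2,x,y)$ are at most mild multiples of $Q^2/L$, $1/N$ and $\delta$. These compensate the distortion. \qed

\section{Renormalization}\label{s.renorm}

Let $\eps_2\ll\eps_1\ll\eps_0$. A map $f:\A\to\A$, not necessarily continuous, is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $f=E_1\circ\tilde W_2\circ E_0\circ\tilde W_1$ on $\A\setminus(\Gamma_{-1}\cup\Gamma_0)$. Here $\tilde W_i$ is obtained from $W_i$ by replacing each gate $h$ by $h\circ(\id+e)$, with its own error $\|e\|_{C^r(B_8)}\leq\eps_2$, and
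$$\|E_0-\id\|_{C^r(B_8)}\leq\eps_0,\qquad\|E_1-\id\|_{C^r(D_0\cup D_1)}\leq\eps_1 ;$$
\item[(A2)] $f(\Gamma_{-1})\subset\Gamma_0^2$ and $f(\Gamma_0^2)\subset\Gamma_1^3$.
\end{itemize}
Three sizes are needed because a few errors are not cancelled. Such an error will only contribute to a larger class at the next level, and $E_0$ will be cancelled entirely.

\begin{proposition}\label{p.renorm}
The constants can be chosen so that the following holds. For every admissible $f$ there is an admissible $f'$ such that, if $f$ has a periodic point of period $p$, then $f'$ has one of period less than $p$.
\end{proposition}

\begin{proof}
We work with $O^{-1}fO$. We follow, during one lap, the disk $z\mapsto\lambda z$, $z\in B_9$, of the cell $j_0$. After the end of $W_2$, we follow only its parts near $D_0$ and $D_1$. They travel through cells and stops, where (A1) applies. We count the passage through the stops as one more block, which carries $h=\id$.

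\smallskip
\textit{Step 1: the maps by which errors are pulled back.} The gates of $KJ$ are covered by Proposition \ref{p.machine}, and $E_0$ is of type I.

Under the partial products of a zoom $Z_a$, a cell is expanded linearly in $\theta$ by at most $N$, then moved during a bounded time, then contracted linearly. Its width is $O(N^{-2})$, so these maps are regular on every cell. They are of type I away from $\theta=a$. This covers $E_1$ and the gates of $O^{\pm1}$, with $a=\frac12$. It also covers the gates of $S$ on the cells $j\neq0$, with $a=0$. Indeed $S$ is the conjugate by $Z_0$ of $O(\log n)$ bounded gates, which are the identity on the images of these cells.

In the cell $0$ and at the stops, the word of $S$ expands our disks linearly to a bounded size, applies fixed maps, and contracts them linearly. So it is regular on them. The other pieces act on the stops when these have size $O(\varrho)$. They are moderate, with an exponent independent of $\varrho$. We fix $\varrho=Q^{-C}$ so that they are regular there too.

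Using fixed smooth cutoffs in $\theta$, we now \emph{set aside}:
\begin{itemize}
\item[(a)] near $\theta=\frac12$, within $\frac38<\theta<\frac58$, the errors of $E_1$ and of the gates of $O^{\pm1}$;
\item[(b)] near $\theta=0$, within $|\theta|<\frac18$, the errors of the gates of $O^{\pm1}$ and $S$, and the errors of all the gates at the stops.
\end{itemize}
Pulled back to our disk, they have total $C^r$ norms at most $Q^C\eps_1$ and $Q^C\eps_2$ respectively.

\smallskip
\textit{Step 2: first order.} Take $r\geq r_0+\nu+1$. The remaining errors of type I add up to a slow noise of size $Q^C\eps_0$ for the letters of the cells. By Proposition \ref{p.slow}, each word $\Sigma(g)$ has a telescoping noise, up to $O(Q^{C-\nu}\eps_0)$. Summing over a block costs a factor $Q^C$.

Sum the errors of type II over the line $i$, in the coordinate $n^\nu z$. The result depends only on $\gamma_i$ and, smoothly, on $i/Q^2$. It is a slow noise of size $Q^C\eps_0$ for the letters of the lines, and Proposition \ref{p.slow} applies to it.

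So there are polynomial fields $Y(j)=O(Q^C\eps_0)$, of period $N$, such that the remaining noise of a block which starts at $j$ and carries $h$ is
\begin{equation}\label{e.block}
h^*Y(j+\ell P)-Y(j)+O(Q^{C-\nu}\eps_0)\quad\text{in }C^0 .
\end{equation}

At the stops, the remaining noise is $\sum_l(p_0+\varrho\,\phi_{i,l})^*X$, where $X=(E_0-\id)+O^*(E_1-\id)$. This sum kills the Taylor polynomial of degree $\nu$ of $X$ at $p_0$. So it is $O(Q^C\varrho^\nu\eps_0)$. Thus \eqref{e.block} holds for this block too, with $Y(N)=Y(0)$ at its two ends.

\smallskip
\textit{Step 3: the nonlinear estimate.} Let $\Psi$ be the unperturbed map from our disk, at the start of a block, to the place where an error $e$ acts. The perturbed block is $\approx h\circ\prod(\id+\hat e)$, where $\hat e=\Psi^*e+O(Q^c\eps_0^2)$ in $C^r$. Here $c$ depends on $r$ but not on $\kappa$.

If $e$ has not been set aside, then Step 1 and item (2) of Proposition \ref{p.round} give
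$$\|D\Psi\|_{C^{2r}}\leq n^{-1/2},\qquad\|(D\Psi)^{-1}\|_{C^{2r}}\leq Q^C .$$
Split $e$ into its Taylor polynomial of degree $r-1$, at a point of the image of $\Psi$, and a remainder. The pull-back of the polynomial is $O(Q^C\eps_0)$ in $C^{2r}$. The pull-back of the remainder is $O(Q^Cn^{-r/2}\eps_0)$ in $C^r$. We take $r\geq4\mu\nu$, so that $n^{-r/2}\leq Q^{-\nu}$.

The pulled back polynomials have a derivative to spare. So, in $C^r$, the product $\prod(\id+\hat e)$ is the identity plus their sum, up to the remainders, the errors set aside, and $O(Q^c\eps_0^2)$. Subtract $h^*Y(j+\ell P)-Y(j)$ from this sum. The difference is $O(Q^C\eps_0)$ in $C^{2r}$, and $O(Q^{C-\nu}\eps_0)$ in $C^0$ by \eqref{e.block}. By interpolation, it is $O(Q^{C-\nu/2}\eps_0)$ in $C^r$.

Change coordinates by $\id+Y(j)$ at the start of each block. Then each block has the form $h\circ(\id+e')$. Let $E_0'$ be the product of the blocks in $\frac38<\theta<\frac58$. Let $E_1'$ be the product of those in $|\theta|<\frac18$, including the stops. Merge every other identity block with a neighboring gate of $W_1$ or $W_2$. The lap becomes $E_1'\tilde W_2'E_0'\tilde W_1'$. For some absolute $C_1\geq1$, the $C^r$ errors of its gates, of $E_1'$ and of $E_0'$ are at most
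$$\epsilon,\qquad\epsilon+Q^{C_1}\eps_2,\qquad\epsilon+Q^{C_1}\eps_1$$
respectively, where
$$\epsilon=Q^{C_1-\nu/2}\eps_0+Q^c\eps_0^2+O(n^{-\kappa}).$$

Since $C_1$ does not depend on $\nu$, we can take $\nu=12C_1$. This determines $\mu$ and $r_0$, then $r$, then $\eta$. Put
$$\eps_0=Q^{-c'},\qquad\eps_1=Q^{-2C_1}\eps_0,\qquad\eps_2=Q^{-4C_1}\eps_0,$$
with $c'$ large. Finally take $\kappa$, and then $n$, large. We get $\epsilon\leq\eps_2$, and the three bounds of (A1) hold.

\smallskip
\textit{Step 4: the other orbits.} Outside $\Gamma_{-1}\cup\Gamma_0$, the map $f$ is $Q^C\eps_0$-close to $F$ in $C^1$. The iterates $F^j$, $j\leq2N$, are $Q^C$-Lipschitz on $\A$. So, during a lap, an orbit of $f$ follows an orbit of $F$ within $Q^C\eps_0$, unless it meets $\Gamma_{-1}\cup\Gamma_0$. In that case it reaches $\Gamma_1^3$ in at most two steps by (A2), and from there it again follows an orbit of $F$. Hence every orbit of $f$ turns around $\A$, in laps of $N+O(1)$ steps.

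Take as a fundamental domain the region between the segment $\xi=j_0-\frac12$ and its image. Identify it with the one of Lemma \ref{l.ideal} by a map close to the identity. We choose this map to be $\id+Y(j_0)$ on our disk, and to be the identity away from this disk and from $I^1$. By Lemma \ref{l.ideal} and \eqref{e.G}, after a complete lap every orbit returns in $\Phi(\A)$. Let $f':\A\to\A$ be the return map in the chart $\Phi$. A periodic orbit of $f$ gives one of $f'$, whose period is the number of laps, hence is smaller.

If $z\in\A\setminus(\Gamma_{-1}\cup\Gamma_0)$, then $\Phi(z)=\iota(z)$ and $F(z)$ lies in the interior of $D_0\cup D_1$. So $f'(z)$ is given by Step 3, and (A1) holds.

To check (A2), suppose first that $\Phi(z)\notin I^2$. Then the lap avoids $\Gamma_{-1}\cup\Gamma_0$, and $f'(z)$ is $Q^C\eps_0$-close to $F(z)$. This gives the required inclusions for $z$. If $\Phi(z)\in I^2$, then $z\in\Gamma_0$. The lap passes through $\Gamma_1^3$, whether or not it meets $\Gamma_{-1}\cup\Gamma_0$. So $f'(z)\in\Gamma_1$ by the last property in \eqref{e.G}. Thus $f'$ is admissible.
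\end{proof}

\section{Proof of Theorems \ref{t.torus} and \ref{t.annulus}}\label{s.proof}

\begin{proof}[Proof of Theorem \ref{t.annulus}]
Fix the constants as in Proposition \ref{p.renorm} and put $r_*=r$. The map $F$ is smooth and isotopic to the inclusion, it sends $\A$ into $\A'$, and $F\approx W_2W_1$. So a map $f$ which is $C^{r_*}$-close enough to $F$ on $\A$ is admissible. Indeed, extend $f-F$ to a small map on a neighborhood of $\A$, put no error on the gates, and take $E_0=\id$ and $E_1=f\circ(W_2W_1)^{-1}$.

If some admissible map had a periodic point, we could choose one with the least possible period. This would contradict Proposition \ref{p.renorm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.torus}]
Take two disjoint essential annuli $\A_1,\A_2\subset\T^2$. Choose a smooth diffeomorphism $f_0$ such that $f_0$ is a copy of $F$ on $\A_1$, $f_0^{-1}$ is a copy of $F$ on $\A_2$, and $f_0(\T^2\setminus\Int\A_2)\subset\Int\A_1$. For $f$ close to $f_0$, every periodic orbit lies in $\A_1$ or in $\A_2$. Both cases are excluded by Theorem \ref{t.annulus}.
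\end{proof}

\begin{proof}[Proof of Corollary \ref{c.closing}]
On a closed surface, start from the time one map of a Morse--Smale gradient flow. Replace a sink by a source surrounded by a trapping annulus, on which the map is $F$. Every nearby diffeomorphism has finitely many periodic points, none of them in the annulus. The annulus is still trapping, so it contains a recurrent point in its interior. This proves (2), and (1) for surfaces.

In dimension at least three, embed $\T^2$ in a ball. Choose a smooth diffeomorphism which induces on this torus the map $f_0$ above, taken isotopic to the identity, and which contracts so strongly in the normal directions that the torus is $r_*$-normally hyperbolic. By the persistence theorem of \cite{HPS}, a $C^{r_*}$-close diffeomorphism has an invariant torus which attracts a fixed neighborhood, and on which the dynamics is $C^{r_*}$-close to $f_0$. This neighborhood contains recurrent points and no periodic point.
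\end{proof}

\end{document}
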